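\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
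\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\iso}{\mathfrak i}
\newcommand{\hRic}{\widehat{\Ric}}

\title[Ricci flow on arbitrary homogeneous spaces]{Ricci flow on arbitrary homogeneous spaces: existence and structure of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ricci flow of invariant metrics on a homogeneous space $G/K$, compact or not, with no assumption on the isotropy representation.
We prove that a singularity forms in finite time if and only if the universal cover is not diffeomorphic to a Euclidean space, which settles the dynamical Alekseevskii conjecture.
We then show that every singularity is the collapse of a homogeneous fibration $H/K\to G/K\to G/H$: the flow converges to an invariant Riemannian metric on the base, and the rescaled fibres converge to an invariant Einstein metric.
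Every such fibration with compact fibre, positive Einstein metric on the fibre and metric on the base arises in this way.
\end{abstract}

\maketitle

\section{Introduction}
Hamilton's \emph{Ricci flow} \cite{Ham} deforms a metric on an $n$-dimensional manifold $M$ according to
\begin{equation*}
\frac{\partial}{\partial t}g(t)=-2\Ric(g(t)).
\end{equation*}
For invariant metrics on a homogeneous space $M=G/K$ this is an ordinary differential equation, the \emph{homogeneous Ricci flow} (HRF).
Buzano \cite{Buz} analysed it on compact spaces with two inequivalent irreducible isotropy summands.
She showed that a type I singularity forms at a finite time $T$.
At that time either $G/K$ shrinks to a point, which requires an invariant Einstein metric, or the fibre $H/K$ of an intermediate group $H$ shrinks and $G/K$ converges to $G/H$ in the Hausdorff--Gromov sense.

In this paper we extend this result to all homogeneous Riemannian manifolds.
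First, we prove that $T$ is finite exactly when the universal cover of $M$ is not diffeomorphic to $\R^n$ (theorem \ref{thm:A}).
Secondly, whenever $T$ is finite, we find a compact intermediate group $H$ such that $g(t)$ converges to an invariant Riemannian metric $\bar g$ on $G/H$, while $g(t)/(T-t)$ converges on $H/K$ to an invariant Einstein metric $g_E$ (theorem \ref{thm:B}).
Finally, we show that all triples $(H,g_E,\bar g)$ occur (theorem \ref{thm:C}), so no further restriction on them is possible.
We do not treat ancient solutions, the other topic of \cite{Buz}; for these see \cite{BLS,KP}.

Let us recall what was known.
Lafuente \cite{Laf} proved that the HRF is immortal if $M$ is covered by $\R^n$.
The converse was posed by B\"ohm and Lafuente \cite{BL1} and is called the \emph{dynamical Alekseevskii conjecture}.
It was established by B\"ohm \cite{Boh} for compact $M$, by Araujo \cite{Ar1,Ar2,Ar3} in dimension at most four and for several classes of groups and metrics, and by Billon \cite{Bil} in dimension five.
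As for singularities, B\"ohm \cite{Boh} showed that they are of type I (see also \cite{BLS}), so that blow-ups subconverge, up to coverings, to products of an Einstein and a flat factor.
He identified the Einstein factor with a fibre $H/K$ when $G/K$ is compact and its isotropy summands are pairwise inequivalent.
More recently, Li \cite{Li} proved that tangent flows of this product form are unique for Ricci flows on closed manifolds.
That theorem describes the flow at the parabolic scale.
Theorem \ref{thm:B} also covers noncompact spaces, produces the group $H$ and determines the limit of the unrescaled metrics.

Our proof of theorem \ref{thm:A} relies on two theorems of B\"ohm and Lafuente: blow-downs of immortal HRFs are expanding solitons \cite{BL1}, and these are solvsolitons \cite{BL2}.
Blow-downs may collapse, so these theorems do not by themselves determine the topology of $M$.
We follow the size of the smallest orbit of a compact semisimple subgroup without fixed points.
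We show that it has to grow faster than $\sqrt t$, and then that it cannot.
For theorem \ref{thm:B}, we separate the shrinking directions by an exponential dichotomy and compare the flow with a dimensionally reduced flow on the fibre.

The paper is organised as follows.
Section \ref{sec:pre} collects the results that we quote.
Section \ref{sec:kill} is about limits of Killing fields, which are used in section \ref{sec:imm} to prove theorem \ref{thm:A}.
Sections \ref{sec:fin} and \ref{sec:blow} contain the proof of theorem \ref{thm:B}.
In section \ref{sec:real} we construct flows with prescribed singular behaviour.

\section{Preliminaries}\label{sec:pre}

\subsection{The Ricci tensor}
Throughout, $G$ is a connected Lie group, $K$ is a compact subgroup and $M=G/K$ has dimension $n$.
Every connected homogeneous Riemannian manifold has this form.
Fix an $\Ad(K)$-invariant splitting $\fg=\fk\oplus\fp$, and identify invariant tensors on $M$ with $\Ad(K)$-invariant tensors on $\fp$.
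If $B$ is the Killing form of $\fg$ and $\{e_i\}$ is a $g$-orthonormal basis of $\fp$, then by \cite[7.38]{Bes}
\begin{equation}\label{eq:ric}
\begin{aligned}
\Ric(g)(X,X)={}&-\frac12B(X,X)-\frac12\sum_i|[X,e_i]_\fp|^2\\
&+\frac14\sum_{i,j}g([e_i,e_j]_\fp,X)^2-g([U,X]_\fp,X),
\end{aligned}
\end{equation}
where $g(U,X)=\tr(Y\mapsto[X,Y]_\fp)$.
Thus $\Ric+\frac12B$ is a universal quadratic expression in $[\cdot,\cdot]_\fp$.

We write $[0,T)$ for the maximal interval of existence of an HRF $g(t)$, and call the flow \emph{immortal} if $T=\infty$.
The letter $C$ denotes positive constants independent of time.

\subsection{Blow-ups and blow-downs}
The following statement combines the type I estimate of \cite{Boh}, Shi's estimates, the blow-up theorem of \cite{Nab,EMT} and the rigidity of homogeneous gradient solitons \cite{PW}.

\begin{theorem}\label{thm:up}
Let $g(t)$ be an HRF with $T<\infty$.
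Then $|\nabla^k\Rm|\le C_k(T-t)^{-1-k/2}$ for all $k\geq0$.
Every sequence $t_j\to T$ has a subsequence along which $(M,g(t_j)/(T-t_j))$ converges in the smooth pointed sense.
The limit is not flat, and is locally the product of an Einstein manifold with Einstein constant $\frac12$ and a Euclidean space, possibly of dimension zero.
\end{theorem}

For immortal flows the convergence is only local.

\begin{theorem}[{\cite[Theorem 1]{BL1}}]\label{thm:down}
Let $g(t)$ be an immortal HRF, $t_j\to\infty$ and $p_j\in M$.
After passing to a subsequence, there are a simply connected homogeneous expanding Ricci soliton $(\Sigma,g_\Sigma(t))_{t>0}$, possibly flat, a small ball $\mathcal B\subset\Sigma$ with centre $o$, and local diffeomorphisms $\varphi_j\colon\mathcal B\to M$ with $\varphi_j(o)=p_j$, such that
\begin{equation*}
\varphi_j^*\big(t_j^{-1}g(t_jt)\big)\to g_\Sigma(t)
\end{equation*}
smoothly on compact subsets of $\mathcal B\times(0,\infty)$.
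\end{theorem}

\subsection{Solvsolitons}\label{sub:solv}
By \cite[Corollary B]{BL2}, every homogeneous expanding soliton is isometric to a solvsoliton.
Lauret \cite[Proposition 4.3, Corollary 4.10]{Lau} describes a simply connected solvsoliton $\Sigma$ as follows.
It has a simply transitive group of isometries $S$ with Lie algebra $\fs=\mathfrak a\oplus\fn\cong T_o\Sigma$.
Here $\fn$ is the nilradical, and $\mathfrak a$ is an abelian algebra of symmetric derivations of $\fn$.
On $\fn$ the Ricci endomorphism is $c\,\mathrm{id}+D_1-\ad A$, where $c<0$ is the soliton constant, $A\in\mathfrak a$, and $D_1$ is the nilsoliton derivation, which is positive definite \cite{Heb}.
Hence
\begin{equation}\label{eq:solv}
\Ric(Y,Y)>c|Y|^2-\langle[A,Y],Y\rangle\qquad\text{for }0\neq Y\in\fn.
\end{equation}
For $Z\in\fs$ the eigenvalues of $\ad Z|_\fs$ are real, and they all vanish exactly when $Z\in\fn$.
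We include the flat case by taking $S=\R^n$, $A=0$ and $c=-\frac12$.
In theorem \ref{thm:down}, $g_\Sigma(t)$ is isometric to $(1-2c(t-1))g_\Sigma(1)$ and exists for all $t>0$.
So the constant of $g_\Sigma(1)$ satisfies
\begin{equation}\label{eq:c}
-2c\le1.
\end{equation}

We denote by $I$ the identity component of the isometry group of $\Sigma$, by $\iso$ its Lie algebra and by $I_x$ the stabiliser of $x$.
As $\Sigma$ is contractible, the groups $I_x$ are exactly the maximal compact subgroups of $I$.

\subsection{The scalar curvature functional}
Let $H/K$ be connected, with $H$ compact, and let $\mathcal M_1$ be the manifold of its invariant metrics of volume one, with the $L^2$ metric.
The scalar curvature $R$ is an analytic function on $\mathcal M_1$, and its gradient $\nabla R$ is minus the traceless Ricci tensor.

\begin{theorem}[{\cite[Theorem A]{BWZ}}]\label{thm:PS}
A sequence in $\mathcal M_1$ along which $C^{-1}\le R\le C$ and $|\nabla R|\to0$ has a convergent subsequence.
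\end{theorem}

If $H$ or $K$ is disconnected, one applies this on the finite cover given by their identity components.

\section{Limits of Killing fields}\label{sec:kill}
In this section $G$ acts effectively, and we regard elements of $\fg$ and $\iso$ as Killing fields.
Let $(\Sigma,g_\Sigma)$ be as in section \ref{sub:solv} and let $\mathcal B$ be a small ball about $o$.
Suppose that $g_j$ are invariant metrics on $M$ and $\varphi_j\colon\mathcal B\to M$ are local diffeomorphisms with $\varphi_j^*g_j\to g_\Sigma$ smoothly.
Define a Euclidean norm on $\fg$ by
\begin{equation*}
\|Z\|_j^2=\big(|Z|_{g_j}^2+|\nabla Z|_{g_j}^2\big)(\varphi_j(o)).
\end{equation*}
For $Z_j\in\fg$ and $Z\in\iso$, we write $Z_j\to Z$ if $\varphi_j^*Z_j\to Z$ smoothly on compact subsets of $\mathcal B$.

Along any curve, the $1$-jet of a Killing field solves a linear ODE determined by the metric.
So it suffices to check convergence of the $1$-jets at one point of $\mathcal B$.
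For the same reason, $Z_j$ subconverges if $\|Z_j\|_j$ is bounded; the limit extends from $\mathcal B$ to $\Sigma$ by \cite{Nom}.

Such limits were used in \cite{Heb,BL1}.
They need not span $T_o\Sigma$, which is the \emph{algebraic collapse} of \cite{BL1}.
The next lemma shows that they are nevertheless normalised by a transitive group.

\begin{lemma}\label{lem:lim}
After passing to a subsequence, there are a subalgebra $\fg_\infty\subset\iso$, linear isomorphisms $\iota_j\colon\fg_\infty\to\fg$ and a closed connected subgroup $\Gamma\subset I$ such that:
\begin{enumerate}
\item $Z_j\to Z$ if and only if $\iota_j^{-1}Z_j\to Z$ in $\fg_\infty$. In this case $\iota_j^{-1}\circ\ad Z_j\circ\iota_j\to\ad Z|_{\fg_\infty}$.
\item $\Gamma$ is transitive on $\Sigma$ and normalises $\fg_\infty$. For each $\gamma\in\Gamma$ there are $\gamma_j\in G$ such that $Z_j\to Z$ implies $\Ad(\gamma_j)Z_j\to\Ad(\gamma)Z$.
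\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\|\cdot\|_j$-orthonormal bases of $\fg$.
Along a subsequence they converge to elements of $\iso$ with orthonormal $1$-jets at $o$.
Let $\fg_\infty$ be their span and let $\iota_j$ match the bases.
Since brackets pass to smooth limits, (i) follows.

Let $\Gamma'$ be the set of isometries $\gamma$ of $\Sigma$ which normalise $\fg_\infty$ and satisfy
\begin{equation*}
\Ad(\gamma)|_{\fg_\infty}=\lim_{j\to\infty}\iota_j^{-1}\circ\Ad(\gamma_j)\circ\iota_j
\end{equation*}
for some $\gamma_j\in G$.
This is a subgroup.
It is closed, because the condition says that the distance from $\Ad(\gamma)|_{\fg_\infty}$ to the set $\iota_j^{-1}\Ad(G)\iota_j$ tends to zero.

Given $x\in\mathcal B$, choose $\gamma_j\in G$ with $\gamma_j\varphi_j(o)=\varphi_j(x)$.
Using the exponential maps of $\varphi_j^*g_j$, put
\begin{equation*}
\psi_j=\exp_x\circ\,(d\varphi_j)_x^{-1}\circ d\gamma_j\circ(d\varphi_j)_o\circ\exp_o^{-1}.
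\end{equation*}
On a fixed neighbourhood of $o$ we have $\varphi_j\psi_j=\gamma_j\varphi_j$, so $\psi_j$ is a local isometry of $\varphi_j^*g_j$.
A subsequence converges smoothly to a local isometry of $\Sigma$.
As $\Sigma$ is complete, analytic and simply connected, this extends to an isometry $\gamma$ with $\gamma(o)=x$.
If $Z_j\to Z$, then $\varphi_j^*\Ad(\gamma_j)Z_j=(\psi_j)_*\varphi_j^*Z_j\to\Ad(\gamma)Z$ near $x$, hence on $\mathcal B$.
Thus $\gamma\in\Gamma'$ for this subsequence.

By a diagonal argument, we may assume that the orbit $\Gamma'o$ contains a dense subset of $\mathcal B$.
The orbit is closed, so it contains $\mathcal B$.
It is therefore also open, and equals $\Sigma$.
Take $\Gamma$ to be the identity component of $\Gamma'$.
\end{proof}

\begin{proposition}\label{prop:nil}
Let $X_1,\dots,X_l$ be a basis of a subalgebra of $\fg$, and suppose that $\rho_j^2=\sum_i\|X_i\|_j^2\to\infty$.
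Then, along a subsequence, $X_i/\rho_j\to Y_i$ with the $Y_i$ not all zero.
After conjugating $S$ by an element of $I_o$, all the $Y_i$ lie in $\fn$.
In particular, they do not all vanish at $o$.
\end{proposition}

\begin{proof}
The limits exist and are not all zero by the choice of $\rho_j$.
They commute, because $[X_i,X_k]/\rho_j^2$ is $\rho_j^{-1}$ times a fixed linear combination of $X_1/\rho_j,\dots,X_l/\rho_j$.

Let $Y$ be one of the $Y_i$.
The eigenvalues of $\ad(X_i/\rho_j)$ tend to zero, so $\ad Y$ is nilpotent on $\fg_\infty$ by lemma \ref{lem:lim}.
Since $[Y,\operatorname{Lie}(\Gamma)]\subset\fg_\infty$, the generalised kernel of $\ad Y$ contains $\operatorname{Lie}(\Gamma)$.

\begin{claim}
$\ad Y$ is nilpotent on $\iso$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $D_h$ and $D_e$ be the hyperbolic and elliptic parts in the real Jordan decomposition of $\ad Y$.
They are derivations of $\iso$, and they vanish on $\operatorname{Lie}(\Gamma)$ and on the centre of $\iso$.

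In particular, $D_h$ commutes with $\Ad(\Gamma)$.
As $I=I_o\Gamma$, the conjugates of $D_h$ under $\Ad(I)$ form a compact set.
If $D_hZ=\lambda Z$ with $\lambda\ne0$, then
\begin{equation*}
e^{s\ad Z}D_he^{-s\ad Z}=D_h-s\lambda\ad Z\qquad\text{for all }s\in\R.
\end{equation*}
So $Z$ is central, whence $D_hZ=0$ and $Z=0$.
Thus $D_h=0$.

The closure of $\exp(\R D_e)$ is a torus $\mathbb T$ of automorphisms of the universal cover $\tilde I$ of $I$.
The identity component $V$ of the centre of $\tilde I$ is a vector group, which $\mathbb T$ fixes pointwise.
For any central $z\in\tilde I$, the map $\alpha\mapsto\alpha(z)z^{-1}$ is then a homomorphism $\mathbb T\to V$, and so is trivial.
Hence $\mathbb T$ acts on $I$, and it fixes $\Gamma$ pointwise.

A maximal compact subgroup of $I\rtimes\mathbb T$ containing $\mathbb T$ meets $I$ in a maximal compact subgroup $I_x$, which is $\mathbb T$-invariant.
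So $\mathbb T$ acts on $\Sigma=I/I_x$ by $\alpha\cdot(yx)=\alpha(y)x$.
This action is trivial, because $\Sigma=\Gamma x$.
For $y\in I$ and $p\in\Sigma$ we get $\alpha(y)p=\alpha(y)(\alpha\cdot p)=\alpha\cdot(yp)=yp$.
Hence $\alpha(y)=y$, and $D_e=0$.
\end{proof}

Since $I=I_oS$, the set $\Ad(I)\fs=\Ad(I_o)\fs$ is a compact subset of a Grassmannian.
In a Grassmannian, every orbit of a unipotent one-parameter group converges to a fixed point, as its Pl\"ucker coordinates are polynomials.
So $\exp(\R\ad Y_1)$ has a nonempty compact set of fixed points in $\Ad(I_o)\fs$.
This set is preserved by the groups $\exp(\R\ad Y_i)$, and by induction they have a common fixed point.
After conjugating $S$ by an element of $I_o$, every $Y_i$ therefore normalises $\fs$.

Write $Y_i=Z+W$ with $Z\in\fs$ and $W(o)=0$.
Then $W$ normalises $\fs$, and $\ad W|_\fs$ is its isotropy action on $T_o\Sigma$, which is skew-symmetric.
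The algebra $\fs+\R W$ is solvable, so by Lie's theorem $\ad Z$ and $\ad W$ are simultaneously triangular on $\fs\otimes\mathbb C$.
Their diagonal entries are real and imaginary respectively, and add up to zero by the claim.
Hence they all vanish, which gives $W=0$ and $Z\in\fn$.
The last assertion holds because $S$ acts freely.
\end{proof}

\section{When the flow is immortal}\label{sec:imm}

\begin{theorem}\label{thm:A}
An HRF on $G/K$ is immortal if and only if the universal cover of $G/K$ is diffeomorphic to $\R^n$.
\end{theorem}

\begin{proof}
The ``if'' part is proved in \cite{Laf}.
For the converse, we lift the flow to the universal cover.
Suppose then that $g(t)$ is immortal, and that $M$ is simply connected and not diffeomorphic to $\R^n$.
We take $G$ to be the identity component of the group of isometries common to all the $g(t)$.

Let $L\supset K$ be a maximal compact subgroup of $G$.
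Then $M$ is diffeomorphic to the product of $L/K$ and a Euclidean space, so $L/K$ is simply connected and not a point.
The compact semisimple group $L'=[L,L]$ has no fixed point in $M$.
Otherwise a conjugate of $L'$ would lie in $K$.
Being a connected semisimple subgroup of $L$, it would lie in $L'$ and so equal $L'$.
Then $L/K$ would be a torus, which is impossible.

Let $X_1,\dots,X_l$ be an orthonormal basis of $\operatorname{Lie}(L')$ for a bi-invariant metric, and put
\begin{equation*}
f(p,t)=\sum_i|X_i|^2_{g(t)}(p),\qquad\ell(t)=\inf_{p\in M}f(p,t).
\end{equation*}
The function $f(\cdot,t)$ is $L'$-invariant, and the orbit $L'p$ has diameter at most $C\sqrt{f(p,t)}$.
In the homogeneous manifold $(M,g(t))$, any sufficiently small orbit has a centre of mass, which would be a fixed point.
So $\ell(t)>0$.

\begin{claim}\label{cl:grow}
$\ell(t)/t\to\infty$ as $t\to\infty$.
\end{claim}
\begin{proof}[Proof of the claim]
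Otherwise $\ell(t_j)/t_j\to\kappa\in[0,\infty)$ for some $t_j\to\infty$.
Put $g_j=g(t_j)/\ell(t_j)$ and choose $p_j$ with $f(p_j,t_j)\le2\ell(t_j)$.
Thus
\begin{equation}\label{eq:one}
\sum_i|X_i|_{g_j}^2\ge1\ \text{ on }M,\qquad\sum_i|X_i|^2_{g_j}(p_j)\le2.
\end{equation}
By theorem \ref{thm:down}, a subsequence is in the setting of section \ref{sec:kill} with $\varphi_j(o)=p_j$.
Indeed, if $\kappa>0$ the limit is a rescaled soliton.
If $\kappa=0$, we compose the maps of that theorem with dilations about $o$, and the limit is flat $\R^n$.

The sequence $\rho_j^2=\sum_i\|X_i\|_j^2$ is bounded.
If it were not, \eqref{eq:one} would force all the limits $Y_i$ in proposition \ref{prop:nil} to vanish at $o$.
So we may assume that $X_i\to Z_i\in\iso$.
The map $X_i\mapsto Z_i$ is a Lie algebra homomorphism.
By Weyl's theorem its image generates a compact subgroup of $I$, which fixes a point $x\in\Sigma$.

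Take $\gamma\in\Gamma$ with $\gamma x=o$, and $\gamma_j$ as in lemma \ref{lem:lim}.
Then
\begin{equation*}
|X_i|_{g_j}(\gamma_j^{-1}p_j)=|\Ad(\gamma_j)X_i|_{g_j}(p_j)\to|\Ad(\gamma)Z_i|(o)=0
\end{equation*}
for all $i$, contradicting \eqref{eq:one}.
\end{proof}

By the claim, for large $j$ we can choose $t_j\ge j$ and $p_j\in M$ with
\begin{equation}\label{eq:pick}
\frac{f(p_j,t_j)}{t_j}\le\Big(1+\frac1j\Big)\inf_{t\ge j}\frac{\ell(t)}{t}.
\end{equation}
Apply theorem \ref{thm:down} to these sequences, and section \ref{sec:kill} to $g_j=g(t_j)/t_j$ and $g_\Sigma=g_\Sigma(1)$.
Now $\rho_j^2\ge f(p_j,t_j)/t_j\to\infty$, so proposition \ref{prop:nil} gives $X_i/\rho_j\to Y_i\in\fn$, not all zero.
Conjugation by $I_o$ does not affect \eqref{eq:solv}.
For $x\in\mathcal B$ let
\begin{equation*}
\hat f(x,t)=\sum_i|Y_i|^2_{g_\Sigma(t)}(x)=\lim_{j\to\infty}\frac{f(\varphi_j(x),t_jt)}{t_j\rho_j^2}.
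\end{equation*}
By \eqref{eq:pick},
\begin{equation}\label{eq:min}
\hat f(x,t)\ge t\,\hat f(o,1)\qquad\text{for }x\in\mathcal B,\ t\ge1.
\end{equation}
In particular $o$ is a minimum of $\hat f(\cdot,1)$.
Differentiating along $\exp(sA)o$, where $|Y_i|(\exp(sA)o)=|e^{-s\ad A}Y_i|(o)$, we find
\begin{equation*}
\sum_i\langle[A,Y_i],Y_i\rangle=0.
\end{equation*}
Now \eqref{eq:min}, \eqref{eq:solv} and \eqref{eq:c} give, in this order,
\begin{equation*}
\hat f(o,1)\le\frac{\partial\hat f}{\partial t}(o,1)=-2\sum_i\Ric(Y_i,Y_i)<-2c\,\hat f(o,1)\le\hat f(o,1).
\end{equation*}
This contradiction proves the theorem.
\end{proof}

\section{When the flow is not immortal}\label{sec:fin}

\begin{theorem}\label{thm:B}
Let $g(t)$ be an HRF on $G/K$ with $T<\infty$.
Then there are a compact group $H$ with $K\subset H\subset G$ and $H/K$ connected of positive dimension, an $H$-invariant metric $g_E$ on $H/K$ with $\Ric(g_E)=\frac12g_E$, and a $G$-invariant Riemannian metric $\bar g$ on $G/H$, such that the following hold as $t\to T$.
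\begin{enumerate}
\item With $\pi\colon G/K\to G/H$ the projection, we have smooth convergence
\begin{equation*}
g(t)\to\pi^*\bar g,\qquad\frac{g(t)|_{H/K}}{T-t}\to g_E.
\end{equation*}
\item $(G/K,g(t))$ converges to $(G/H,\bar g)$ in the pointed Hausdorff--Gromov sense, and in the unpointed sense if $G/K$ is compact.
\item $(G/K,g(t)/(T-t))$ converges in the smooth pointed sense to the product $(H/K,g_E)\times\R^{\dim G/H}$.
\end{enumerate}
\end{theorem}

No subsequence is taken, and (i) determines $H$, $g_E$ and $\bar g$ uniquely.
The case $H=G$ is the one in which the whole space shrinks to a point.
We prove (i) in this section, and (ii) and (iii) in the next.

Put $\tau=T-t$ and $s=-\log\tau$.
A dot denotes $d/dt$ and a prime denotes $d/ds=\tau\,d/dt$.
Norms, including those implicit in $O(\cdot)$ and $o(\cdot)$, are taken with respect to the metric at time $t$.
We write $|\cdot|_0$ for the norm of $g(0)$.

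\subsection{The shrinking directions}
Let $P$ be $2\tau$ times the Ricci endomorphism of $g(t)$, so that $g'=-g(P\cdot,\cdot)$.
By the evolution equation of the Ricci tensor, $P'$ is a universal expression in the curvature of $g(t)/\tau$ and its covariant derivatives.
On a product as in theorem \ref{thm:up}, $P$ is the projection onto the Einstein factor and this expression vanishes.
As that theorem applies to every sequence of times,
\begin{equation*}
|P^2-P|\to0,\qquad|P'|\to0,\qquad\liminf\tr P\ge1.
\end{equation*}
For $t$ near $T$, let $\Pi$ be the spectral projection of $P$ for the eigenvalues near $1$.
It is $g(t)$-orthogonal and $\Ad(K)$-equivariant, and has constant rank $m\ge1$.
Writing it as a contour integral of the resolvent of $P$, we obtain
\begin{equation}\label{eq:Pi}
|P-\Pi|\to0,\qquad|\Pi'|\to0,\qquad|\nabla\Pi|\le C\tau^{-1/2}.
\end{equation}
The next lemma replaces the moving spaces $\im\Pi$ and $\ker\Pi$ by fixed ones.
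Its proof is the usual cone argument for exponential dichotomies, cf.\ \cite{Cop}.

\begin{lemma}\label{lem:split}
There is a time-independent $\Ad(K)$-invariant splitting $\fp=\fm\oplus\fq$, with $\dim\fm=m$, such that uniformly in $v\in\fm$ and $w\in\fq$
\begin{equation}\label{eq:angle}
|v-\Pi v|=o(1)|v|,\qquad|\Pi w|=o(1)|w|,\qquad g(v,w)=o(1)|v||w|.
\end{equation}
Moreover, for every $\epsilon>0$ there is $C$ such that
\begin{equation}\label{eq:rates}
\begin{gathered}
C^{-1}\tau^{\frac12+\epsilon}|v|_0\le|v|\le C\tau^{\frac12-\epsilon}|v|_0,\\
C^{-1}\tau^{\epsilon}|w|_0\le|w|\le C\tau^{-\epsilon}|w|_0.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
For a fixed nonzero $X\in\fp$, let $y=g(\Pi X,X)/g(X,X)\in[0,1]$.
By \eqref{eq:Pi},
\begin{equation*}
|y'+y(1-y)|\le\eta(s),
\end{equation*}
where $\eta$ is independent of $X$ and decreases to zero.
Fix $s_0$ with $\eta(s_0)<\frac14$.
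For $s\ge s_0$, the condition $y\le\frac12$ is preserved forwards in time.

Let $\fq=\ker\Pi(s_0)$.
On $\fq$ we have $y\le\frac12$, so $y'\le-\frac12y+\eta$ and $y\to0$ uniformly.

Let $\fm$ be a limit in the Grassmannian of $\im\Pi(s_j)$, for some $s_j\to\infty$.
Vectors in $\im\Pi(s_j)$ have $y>\frac12$ on $[s_0,s_j]$, so vectors in $\fm$ have $y\ge\frac12$ for all $s\ge s_0$.
For these, $z=1-y$ satisfies $z'\ge\frac12z-\eta$.
Since $z$ is bounded, this forces $z\le2\eta$.
Hence $\fm\cap\fq=0$ and \eqref{eq:angle} holds.

Finally, $(\log|X|^2)'=-y+o(1)$ tends uniformly to $-1$ on $\fm$ and to $0$ on $\fq$.
Integration gives \eqref{eq:rates}.
\end{proof}

From now on $\epsilon=\frac1{24}$.

\begin{lemma}
$\fh=\fk\oplus\fm$ is a subalgebra of $\fg$.
\end{lemma}

\begin{proof}
Let $X,Y\in\fm$.
By \eqref{eq:angle}, for $t$ near $T$ there is a unique $X_t\in\im\Pi$ with $X_t-X\in\fq$, and $|X_t-X|\le|X|$.
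By \eqref{eq:rates}, $|X_t-X|_0\le C\tau^{\frac12-2\epsilon}\to0$.
Define $Y_t$ in the same way, so that $Z_t=[X_t,Y_t]_\fp\to[X,Y]_\fp$.

The vector $Z_t-\Pi Z_t$ is the value on $(X_t,Y_t)$ of the Frobenius tensor of the invariant distribution $\im\Pi$.
Therefore
\begin{equation*}
|Z_t-\Pi Z_t|\le2|\nabla\Pi||X_t||Y_t|\le C\tau^{\frac12-2\epsilon}.
\end{equation*}
Write $Z_t=v_t+w_t\in\fm\oplus\fq$.
As $|v_t|_0$ is bounded, $|v_t|\le C\tau^{\frac12-\epsilon}$.
So
\begin{equation*}
|w_t|\le2|w_t-\Pi w_t|\le2|Z_t-\Pi Z_t|+2|v_t|\le C\tau^{\frac12-2\epsilon}.
\end{equation*}
Hence $|w_t|_0\le C\tau^{\frac12-3\epsilon}\to0$, which means that $[X,Y]_\fp\in\fm$.
\end{proof}

\subsection{The intermediate group}
The connected Lie subgroup of $G$ with Lie algebra $\fh$ is normalised by $K$.
Let $H$ be its product with $K$, endowed with its own Lie group topology.
Then $F=H/K$ is a connected manifold of dimension $m$.
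We do not yet know that $H$ is closed in $G$.

Let $\theta$ be the representation of $H$ on $\fg/\fh\cong\fq$.
Consider the In\"on\"u--Wigner contraction $\widehat G=H\ltimes_\theta\fq$, in which $\fq$ is abelian.
Its Lie algebra is the $K$-module $\fg$ with a new bracket.
So the scalar product $g(t)$ on $\fp$ also defines an invariant metric on $\widehat M=\widehat G/K=\fq\times F$.
We denote its Ricci tensor by $\hRic$.

\begin{lemma}\label{lem:contr}
$\Ric(g(t))=\hRic+O(\tau^{-3/4})$.
\end{lemma}

\begin{proof}
The $\fp$-part of the new bracket consists of fixed maps $\fm\times\fm\to\fm$ and $\fm\times\fq\to\fq$.
By lemma \ref{lem:split} it is $O(\tau^{-\frac12-3\epsilon})$.
It differs from $[\cdot,\cdot]_\fp$ by fixed maps $\fm\times\fq\to\fm$ and $\fq\times\fq\to\fp$, which are $O(\tau^{-3\epsilon})$.
The two Killing forms agree on $\fh\times\fh$, since $\fh$ acts on $\fh$ and on $\fg/\fh$ in the same way for both brackets.
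Their difference is therefore $O(\tau^{-\frac12-2\epsilon})$.
By \eqref{eq:ric}, the Ricci tensors differ by $O(\tau^{-\frac12-6\epsilon})$.
\end{proof}

Let $\fq^\perp$ be the $g(t)$-orthogonal complement of $\fq$ in $\fp$.
By \eqref{eq:angle}, $\Pi$ differs by $o(1)$ from the orthogonal projection onto $\fq^\perp$.
Hence
\begin{equation}\label{eq:blocks}
\hRic|_{\fq}=o(\tau^{-1}),\qquad\hRic|_{\fq^\perp}=\frac{1}{2\tau}g|_{\fq^\perp}+o(\tau^{-1}),
\end{equation}
and the same holds for $\Ric(g(t))$.

The metric on $\widehat M=\fq\times F$ is invariant under translations in the variable $w\in\fq$.
It can thus be written uniquely as
\begin{equation*}
b+a(dw+\omega,dw+\omega).
\end{equation*}
Here $b$ is an $H$-invariant metric on $F$, $\omega$ is an $H$-equivariant $\fq$-valued $1$-form on $F$, and $a$ is an $H$-equivariant map from $F$ to the space $\mathcal P$ of scalar products on $\fq$.
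We give $\mathcal P$ the complete, nonpositively curved metric $|\xi|^2=\tr(a^{-1}\xi a^{-1}\xi)$.
By \eqref{eq:angle}, at the base point of $F$
\begin{equation}\label{eq:ab}
a=g(t)|_\fq,\qquad b=(1+o(1))\,g(t)|_\fm.
\end{equation}

The closed $1$-form $\chi=d\log\det a$ on $\widehat M$ is $\widehat G$-invariant, so its length and divergence are constant.
Bochner's formula gives $\hRic(\chi^\sharp,\chi^\sharp)=-|\nabla\chi|^2\le0$.
But $\chi^\sharp\in\fq^\perp$, so \eqref{eq:blocks} implies that $\chi=0$ for $t$ near $T$.
That is, $\det a$ is constant on $F$.

Let $\Omega=d\omega$, and let $\sigma=\Delta a-\tr_b(da\,a^{-1}da)$ be the tension field of the map $a$.
We measure $\fq$-valued forms using $b$ and $a$, summing over increasing indices, and let $d^*$ be the corresponding formal adjoint of $d$.
For $X$ tangent to $F$, let $\tilde X=X-\omega(X)$ be its horizontal lift.
As $\det a$ is constant, the standard formulae for such metrics \cite[Section 4]{Lot} read
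\begin{equation}\label{eq:KK}
\begin{aligned}
\hRic(w,w)&=-\tfrac12\sigma(w,w)+\tfrac12|a(\Omega,w)|^2,\\
\hRic(\tilde X,w)&=\tfrac12a(d^*\Omega(X),w),\\
\hRic(\tilde X,\tilde X)&=\Ric(b)(X,X)-\tfrac14|da(X)|^2-\tfrac12|\Omega(X,\cdot)|^2.
\end{aligned}
\end{equation}
The last line and \eqref{eq:blocks} give
\begin{equation}\label{eq:myers}
\Ric(b)\ge\frac{1-o(1)}{2\tau}\,b.
\end{equation}
By Myers' theorem, $F$ is compact and $(F,b)$ has diameter $O(\sqrt\tau)$.
Since $K$ is compact, \emph{$H$ is compact}.

\subsection{The base}
The bounds \eqref{eq:rates} still allow $g(t)|_\fq$ to degenerate slowly.
We now exclude this.
Put
\begin{equation*}
u_1=|\Omega|^2,\qquad u_2=|da|^2.
\end{equation*}
All scalars built from equivariant data are constant on $F$.
They equal their averages, so we may integrate by parts in them.

\begin{lemma}\label{lem:gap}
We have
\begin{equation*}
|d^*\Omega|^2\ge\frac{1-o(1)}{\tau}\,u_1,\qquad|\sigma|^2\ge\frac{1-o(1)}{2\tau}\,u_2.
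\end{equation*}
Moreover, the diameter of $a(F)\subset\mathcal P$ tends to zero.
\end{lemma}

\begin{proof}
The second inequality follows from \eqref{eq:myers} and the integrated Bochner formula for maps into nonpositively curved spaces \cite{ES}.

We have $\tr_a\sigma=\Delta\log\det a=0$.
So the trace of the first line of \eqref{eq:KK}, together with \eqref{eq:blocks}, gives $u_1=o(\tau^{-1})$.
The same line then gives $\sigma=o(\tau^{-1})$, and hence $u_2=o(\tau^{-1})$.
As $F$ has diameter $O(\sqrt\tau)$, the diameter of $a(F)$ tends to zero.

For a coclosed real $1$-form $\zeta$ on $F$, the Weitzenb\"ock formula and the pointwise inequality $|\nabla\zeta|^2\ge\frac12|d\zeta|^2$ give the classical estimate
\begin{equation*}
\int_F|d\zeta|^2\ge2\int_F\Ric(b)(\zeta,\zeta)\ge\frac{1-o(1)}\tau\int_F|\zeta|^2.
\end{equation*}
By Hodge theory, $\Omega=d\omega_0$ for a $\fq$-valued $1$-form $\omega_0$ with coclosed components.
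Apply the estimate to the components in a basis of $\fq$ which is orthonormal for $a$ at the base point.
Since $a$ is constant on $F$ up to factors $1+o(1)$, we get $\|\omega_0\|_{L^2}^2\le(1+o(1))\tau\|\Omega\|_{L^2}^2$.
The first inequality now follows from
\begin{equation*}
\|\Omega\|^2_{L^2}=\langle d^*\Omega,\omega_0\rangle_{L^2}\le\|d^*\Omega\|_{L^2}\|\omega_0\|_{L^2}.\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{prop:base}
We have $u_1+u_2\le C\tau^{-1/2}$.
Moreover, $g(t)|_\fq$ converges to a positive definite $\theta(H)$-invariant scalar product $\bar g$.
\end{proposition}

\begin{proof}
The components of $\dot g$ are
\begin{equation*}
\dot g(w,w)=\dot a(w,w),\qquad\dot g(\tilde X,w)=a(\dot\omega(X),w),\qquad\dot g(\tilde X,\tilde X)=\dot b(X,X).
\end{equation*}
So lemma \ref{lem:contr} and \eqref{eq:KK} turn the HRF into
\begin{equation}\label{eq:system}
\begin{aligned}
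\dot\omega&=-d^*\Omega+O(\tau^{-3/4}),\\
\dot a&=\sigma+O(u_1+\tau^{-3/4}),\\
\dot b&=-2\Ric(b)+O(u_1+u_2+\tau^{-3/4}).
\end{aligned}
\end{equation}
In addition, by \eqref{eq:blocks},
\begin{equation}\label{eq:rough}
\dot a=o(\tau^{-1}),\qquad\dot b=-\tau^{-1}b+o(\tau^{-1}).
\end{equation}
We differentiate $u_1$ using \eqref{eq:rough}, integrate by parts, and then use \eqref{eq:system} and lemma \ref{lem:gap}.
For $t$ near $T$ this gives
\begin{align*}
\dot u_1&=2\langle\dot\omega,d^*\Omega\rangle+\frac{2+o(1)}\tau u_1\\
&\le-\frac{15}8|d^*\Omega|^2+C\tau^{-3/2}+\frac{2+o(1)}\tau u_1\le\frac{u_1}{4\tau}+C\tau^{-3/2}.
\end{align*}
Thus $\frac d{dt}(\tau^{1/4}u_1)\le C\tau^{-5/4}$, and so $u_1\le C\tau^{-1/2}$.

It follows that $\dot a=\sigma+O(\tau^{-3/4})$.
In the same way,
\begin{equation}\label{eq:u2}
\begin{aligned}
\dot u_2&=-2\langle\dot a,\sigma\rangle+\frac{1+o(1)}\tau u_2\\
&\le-\frac{15}8|\sigma|^2+C\tau^{-3/2}+\frac{1+o(1)}\tau u_2\le\frac{u_2}{4\tau}+C\tau^{-3/2},
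\end{aligned}
\end{equation}
and so $u_2\le C\tau^{-1/2}$.

Inserting this bound in the first inequality of \eqref{eq:u2} gives $\frac{15}8|\sigma|^2\le-\dot u_2+C\tau^{-3/2}$.
On a time interval $\{r/2\le\tau\le r\}$ we therefore have $\int|\sigma|^2dt\le Cr^{-1/2}$, and hence $\int|\sigma|\,dt\le Cr^{1/4}$.
Summing over dyadic values of $r$, we find that $\int^T|\dot a|\,dt<\infty$.
So the curve $g(t)|_\fq$ has finite length in the complete space $\mathcal P$, and converges to some $\bar g\in\mathcal P$.
The $\theta(H)$-orbit of $g(t)|_\fq$ is $a(F)$, whose diameter tends to zero.
Hence $\bar g$ is $\theta(H)$-invariant.
\end{proof}

As $\fq\cong\fg/\fh$, the scalar product $\bar g$ is a $G$-invariant metric on $G/H$.
Since $g(t)|_\fm\to0$, we have proved that $g(t)\to\pi^*\bar g$.

\subsection{The fibre}
We combine theorem \ref{thm:PS} with the \L ojasiewicz inequality, as is done for ancient solutions in \cite{BLS}.
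Here the gradient flow carries an exponentially small error.

\begin{proposition}\label{prop:fibre}
The metrics $\beta=b/\tau$ converge to an $H$-invariant metric $g_E$ on $F$ with $\Ric(g_E)=\frac12g_E$.
\end{proposition}

\begin{proof}
By \eqref{eq:system}, \eqref{eq:rough} and proposition \ref{prop:base}, in the norm of $\beta$ we have
\begin{equation*}
\beta'=\beta-2\Ric(\beta)+O(e^{-s/4}),\qquad\beta'\to0.
\end{equation*}
In particular $\Ric(\beta)-\frac12\beta\to0$ and $R(\beta)\to\frac m2$.
Let $\lambda=\Vol(F,\beta)^{2/m}$, which is bounded above by Bishop's theorem.
The curve $x=\beta/\lambda$ in $\mathcal M_1$ satisfies
\begin{equation}\label{eq:grad}
x'=\frac2\lambda\nabla R(x)+O(e^{-s/4}),\qquad R(x)=\Big(\frac m2+o(1)\Big)\lambda,\qquad|\nabla R(x)|=o(\lambda).
\end{equation}
Hence $(\log R(x))'\ge-Ce^{-s/4}$, so $R(x)$ and $\lambda$ are bounded away from zero for large $s$.
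By theorem \ref{thm:PS}, the curve $x$ is precompact in $\mathcal M_1$.

Put $N=|\nabla R(x)|+e^{-s/4}$, so that $|x'|\le CN$.
By \eqref{eq:grad}, for a large constant $C_1$,
\begin{equation*}
\big(R(x)-C_1e^{-s/2}\big)'\ge C^{-1}N^2.
\end{equation*}
So $R(x)$ has a limit $R_\infty$, and $\Phi=R_\infty-R(x)+C_1e^{-s/2}$ is positive and decreases to zero.

The set of limit points of $x$ is compact, and $R=R_\infty$ on it.
Cover it by finitely many neighbourhoods in which the \L ojasiewicz gradient inequality holds.
We obtain $\alpha\in[\frac12,1)$ such that $|R(x)-R_\infty|^\alpha\le C|\nabla R(x)|$ for large $s$.
Then $\Phi^\alpha\le CN$, and
\begin{equation*}
-(\Phi^{1-\alpha})'=-(1-\alpha)\Phi^{-\alpha}\Phi'\ge C^{-1}N.
\end{equation*}
Thus $x$ has finite length and converges.
So do $\lambda=R(x)/R(\beta)$ and $\beta=\lambda x$, and the limit satisfies $\Ric(g_E)=\frac12g_E$.
\end{proof}

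By \eqref{eq:ab}, $g(t)|_\fm/\tau\to g_E$.
For invariant tensors, convergence at one point implies smooth convergence.
This proves part (i) of theorem \ref{thm:B}.

\section{The collapse and its blow-up}\label{sec:blow}
We now prove the remaining parts of theorem \ref{thm:B}.

\begin{proof}[Proof of (ii)]
By \eqref{eq:angle} and proposition \ref{prop:base}, $g(t)\ge(1-o(1))\pi^*\bar g$.
On the other hand, the fibres of $\pi$ are compact, so every path in $G/H$ lifts to a path tangent to the invariant distribution $\fq$.
The $g(t)$-length of the lift is $1+o(1)$ times the $\bar g$-length of the path.
Since the fibres have diameter $O(\sqrt\tau)$,
\begin{equation*}
\big|\dist_{g(t)}(p,p')-\dist_{\bar g}(\pi p,\pi p')\big|\le o(1)\dist_{\bar g}(\pi p,\pi p')+C\sqrt\tau
\end{equation*}
uniformly in $p,p'\in M$.
As $\pi$ is onto, (ii) follows.
\end{proof}

For $r>0$, let $\delta_r\colon\fg\to\fg$ be the identity on $\fh$ and multiplication by $r$ on $\fq$.

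\begin{proof}[Proof of (iii)]
Put $r=\sqrt\tau$.
By (i) and \eqref{eq:angle},
\begin{equation}\label{eq:conv}
r^{-2}\delta_r^*g(t)\to g_E\oplus\bar g\qquad\text{on }\fm\oplus\fq.
\end{equation}
Define $\Psi_r\colon\fq\times F\to M$ by $\Psi_r(w,hK)=\exp(rw)hK$.
The map $\Psi_1$ is a local trivialisation of $\pi$ near $\{0\}\times F$.
So the $\Psi_r$ are embeddings on open sets which exhaust $\fq\times F$ as $r\to0$.

For $\xi\in\fq$ and $X\in\fm$, the differential of $\Psi_r$ at $(w,hK)$ sends $(\xi,h_*X)$ to the translate by $\exp(rw)h$ of
\begin{equation*}
X+r\big(\Ad(h^{-1})J(rw)\xi\big)_\fp,\qquad J(w)=\frac{1-e^{-\ad w}}{\ad w}.
\end{equation*}
The image of this vector under $\delta_r^{-1}$ extends smoothly in $(r,w,h)$ to $r=0$, where it equals $X+\theta(h^{-1})\xi$.
By \eqref{eq:conv} and the $\theta(H)$-invariance of $\bar g$, the metrics $\Psi_r^*(g(t)/\tau)$ converge smoothly on compact sets to the product of the Euclidean space $(\fq,\bar g)$ and $(F,g_E)$.
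\end{proof}

\section{Which singular behaviours occur}\label{sec:real}

\begin{theorem}\label{thm:C}
Let $H$ be a compact group with $K\subset H\subset G$ and $H/K$ connected of positive dimension.
Let $g_E$ be an $H$-invariant metric on $H/K$ with $\Ric(g_E)=\frac12g_E$, and let $\bar g$ be any $G$-invariant metric on $G/H$.
Then there is an HRF on $G/K$ with $T<\infty$ whose data in theorem \ref{thm:B} are $(H,g_E,\bar g)$.
\end{theorem}

\begin{proof}
Choose an $\Ad(H)$-invariant complement $\fq$ of $\fh$ in $\fg$ and an $\Ad(K)$-invariant complement $\fm$ of $\fk$ in $\fh$.
Let $\fp=\fm\oplus\fq$, and let $E\colon\fp\to\fq$ be the projection along $\fm$.
The brackets $\delta_r^{-1}[\delta_r\cdot,\delta_r\cdot]$ are polynomial in $r$, and at $r=0$ they give the Lie algebra of $H\ltimes\fq$.

For an $\Ad(K)$-invariant scalar product $x$ on $\fp$, let $\Ric_r(x)$ be given by \eqref{eq:ric} for this bracket.
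It is smooth in $(x,r)$ for $r\in\R$ and invariant under scaling of $x$.
For $r>0$ it satisfies $\Ric_r(\delta_r^*g)=\delta_r^*\Ric(g)$.
In the variables $r=\sqrt{T-t}$ and $x=r^{-2}\delta_r^*g$, the HRF is therefore the smooth autonomous system
\begin{equation*}
x'=x-2\Ric_r(x)-\tfrac12\big(x(E\cdot,\cdot)+x(\cdot,E\cdot)\big),\qquad r'=-\tfrac12r.
\end{equation*}
For $r=0$, the scalar product $x_0=g_E\oplus\bar g$ defines a Riemannian product on $H/K\times\fq$.
So $\Ric_0(x_0)=\frac12g_E\oplus0$, and $(x_0,0)$ is an equilibrium.

The covector $dr$ is an eigenvector of the transposed linearisation with eigenvalue $-\frac12$.
It annihilates the generalised eigenspaces of all other eigenvalues, so it does not vanish on the stable subspace.
By the stable manifold theorem, which does not require hyperbolicity \cite{Kel}, there is a manifold tangent to this subspace whose points flow to $(x_0,0)$.
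This manifold contains a point with $r>0$.
The trajectory of that point is an HRF with $g(t)\to\pi^*\bar g$ and $g(t)|_\fm/(T-t)\to g_E$.
\end{proof}

Since $\bar g$ is again an invariant Riemannian metric, the flow can be restarted from it.

\begin{corollary}
Every HRF on $G/K$ continues canonically through at most $n/2$ singular times, at each of which a compact Einstein fibre collapses.
It ends as a point or as an immortal flow on a space covered by a Euclidean space.
If $G/K$ is compact with finite fundamental group, it ends as a point.
\end{corollary}

\begin{proof}
Apply theorems \ref{thm:A} and \ref{thm:B} repeatedly.
Each fibre has positive Ricci curvature, so the dimension drops by at least two.
The fibres are connected, so compactness and finiteness of the fundamental group pass to the base.
\end{proof}

\begin{example}
Suppose that $\fp=\fp_1\oplus\fp_2$ has two inequivalent irreducible summands, and that $\fk\oplus\fp_2$ is not a subalgebra.
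Then $\fm$ is $\fp$ or $\fp_1$, and these are the two behaviours found in \cite{Buz}.
For any number of summands, equivalent or not, theorem \ref{thm:B} shows that a flow which shrinks to a point converges after rescaling to an invariant Einstein metric.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ar1} R. Araujo, \emph{On the isometry group of immortal homogeneous Ricci flows}, arXiv:2310.18182.

\bibitem{Ar2} R. Araujo, \emph{Long-time behavior of awesome homogeneous Ricci flows}, Pacific J. Math. \textbf{331} (2024).

\bibitem{Ar3} R. Araujo, \emph{Finite extinction time of a family of homogeneous Ricci flows}, arXiv:2507.05097.

\bibitem{Bes} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Bil} M. Billon, \emph{The dynamical Alekseevskii conjecture in dimension five}, arXiv:2507.17781.

\bibitem{Boh} C. B\"ohm, \emph{On the long time behavior of homogeneous Ricci flows}, Comment. Math. Helv. \textbf{90} (2015), 543--571.

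\bibitem{BL1} C. B\"ohm and R. A. Lafuente, \emph{Immortal homogeneous Ricci flows}, Invent. Math. \textbf{212} (2018), arXiv:1701.00628.

\bibitem{BL2} C. B\"ohm and R. A. Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J. Amer. Math. Soc. \textbf{36} (2023), arXiv:2107.04210.

\bibitem{BLS} C. B\"ohm, R. A. Lafuente and M. Simon, \emph{Optimal curvature estimates for homogeneous Ricci flows}, Int. Math. Res. Not. (2019), arXiv:1604.02625.

\bibitem{BWZ} C. B\"ohm, M. Wang and W. Ziller, \emph{A variational approach for compact homogeneous Einstein manifolds}, Geom. Funct. Anal. \textbf{14} (2004), 681--733.

\bibitem{Buz} M. Buzano, \emph{Ricci flow on homogeneous spaces with two isotropy summands}, arXiv:1209.3048.

\bibitem{Cop} W. A. Coppel, \emph{Dichotomies in stability theory}, Lecture Notes in Math. 629, Springer, 1978.

\bibitem{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964).

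\bibitem{EMT} J. Enders, R. M\"uller and P. M. Topping, \emph{On type-I singularities in Ricci flow}, Comm. Anal. Geom. \textbf{19} (2011).

\bibitem{Ham} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982).

\bibitem{Heb} J. Heber, \emph{Noncompact homogeneous Einstein spaces}, Invent. Math. \textbf{133} (1998).

\bibitem{Kel} A. Kelley, \emph{The stable, center-stable, center, center-unstable, unstable manifolds}, J. Differential Equations \textbf{3} (1967).

\bibitem{KP} A. M. Krishnan and F. Pediconi, \emph{On the long time behavior of ancient homogeneous Ricci flows}, arXiv:2602.15661.

\bibitem{Laf} R. A. Lafuente, \emph{Scalar curvature behavior of homogeneous Ricci flows}, J. Geom. Anal. \textbf{25} (2015), arXiv:1212.6558.

\bibitem{Lau} J. Lauret, \emph{Ricci soliton solvmanifolds}, J. Reine Angew. Math. \textbf{650} (2011), arXiv:1002.0384.

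\bibitem{Li} Y. Li, \emph{Strong uniqueness of generalized cylindrical tangent flows}, arXiv:2611.41106.

\bibitem{Lot} J. Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. \textbf{85} (2010).

\bibitem{Nab} A. Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. \textbf{645} (2010).

\bibitem{Nom} K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960).

\bibitem{PW} P. Petersen and W. Wylie, \emph{On gradient Ricci solitons with symmetry}, Proc. Amer. Math. Soc. \textbf{137} (2009).

\end{thebibliography}

\end{document}
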